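# The Eisenbud–Harris conjecture on curves of high genus: the range $r\ge 6\alpha-3$, and a linear degree bound in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eisenbud and Harris conjectured that an integral curve in $\mathbb P^r$ of degree $d\ge 2r+2\alpha-1$ and genus greater than $\pi_\alpha(d,r)$ lies on a surface of degree at most $r+\alpha-2$. This was known for $\alpha\le 2$, and for $d$ exponentially large in $r$. We prove the conjecture for every $\alpha$ and all $r\ge 6\alpha-3$. For all $\alpha\le r-2$ we replace the exponential degree bound by a linear one.

## 1. Introduction

For $0\le\alpha\le r-2$ put $\delta=r+\alpha-1$ and write $d-1=\lambda\delta+\varepsilon$ with $0\le\varepsilon<\delta$. Set
$$\mu=\max\Big(0,\Big\lfloor\frac{\alpha-r+2+\varepsilon}{2}\Big\rfloor\Big),\qquad \pi_\alpha(d,r)=\binom{\lambda}{2}\delta+\lambda(\varepsilon+\alpha)+\mu .$$
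Thus $\pi_0$ is Castelnuovo's bound. Two conjectures have guided Castelnuovo theory since the work of Eisenbud and Harris [H]. We state them as in [P].

**Conjecture A.** *Let $X\subset\mathbb P^r_{\mathbb C}$ be an integral nondegenerate curve of degree $d\ge 2r+2\alpha-1$ with $p_a(X)>\pi_\alpha(d,r)$. Then $X$ lies on a surface of degree at most $r+\alpha-2$.*

Let $k$ be algebraically closed of characteristic $0$. A finite spanning set $\Gamma\subset\mathbb P^n(k)$ is in *symmetric position* if some group of automorphisms of $k$, acting on coordinates, preserves $\Gamma$ and induces all its permutations. The generic hyperplane section of an integral nondegenerate curve is an example. We write $h_\Gamma$ for the Hilbert function.

**Conjecture B** (see also [Re]). *Let $1\le m\le n-2$. If $d\ge 2n+2m+1$ points $\Gamma\subset\mathbb P^n$ are in symmetric position and $h_\Gamma(2)=2n+m$, then $\Gamma$ lies on a curve of degree at most $n+m-1$.*

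**Previous results.**

- Conjecture A is known for $\alpha=1$ (Fano; Eisenbud–Harris [H]) and for $\alpha=2$, $r\ge8$ (Petrakiev [P]). Petrakiev also treats $\alpha=3,4$ in short intervals of $d$.
- For general $\alpha$ it is known when $d\ge 2^{r+1}$ and $r\ge8$ [H, Theorem 3.22].
- Conjecture B is known for $m=1$ (Castelnuovo), $m=2$ (Fano; [H]), $m=3$ [Ci, P], and $m=4$, $n\ge7$ [P].
- For general $m$ it is known when $\Gamma$ lies on a rational normal surface scroll (Fano; [Re]). Rathmann [Ra] proved an infinitesimal version.

**New results.**

**Theorem 1.** *Let $1\le\alpha\le r-2$, and let $X\subset\mathbb P^r_{\mathbb C}$ be an integral nondegenerate curve of degree $d$ with $p_a(X)>\pi_\alpha(d,r)$. Assume one of the following:*

*(a) $r\ge 6\alpha-3$ and $d\ge 2r+2\alpha-1$;*

*(b) $d\ge 2^{15}(r+\alpha-1)$.*

*Then $X$ lies on an integral surface of degree at most $r+\alpha-2$.*

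**Theorem 2.** *Conjecture B holds for all $m\ge1$ and $n\ge 6m-4$. The curve is an irreducible component of the intersection of the quadrics containing $\Gamma$.*

Reid [Re] conjectured that a canonical surface with $K^2<4p_g-12$ lies on a threefold component of the intersection of its quadrics. The cases $m\le4$ of Conjecture B give this only for bounded $K^2-3p_g$. We reach slope $19/6$.

**Corollary 3.** *Consider a minimal complex surface of general type with $q=0$, birational canonical map and $6K^2\le 19p_g-47$. Its canonical image lies on a threefold of degree at most $K^2-2p_g+4$, which is a component of the intersection of the quadrics containing that image.*

Conjecture A is not decided here when both $r<6\alpha-3$ and $d<2^{15}(r+\alpha-1)$. Some restriction is needed in that range. A smooth intersection of four quadrics in $\mathbb P^5$ has genus $17>\pi_3(16,5)=15$, and by Bézout it lies on no surface of degree at most $6$.

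**Method.** We follow the scheme that Chiantini et al. [C+] use for intersections of curves in $\mathbb P^4$: constrain the Hilbert function of a hyperplane section by monodromy, find a curve through the section, and lift it to a surface. Their key idea is to bound the intersection of two curves by the genus of their union. We extend it to $\mathbb P^n$ in Lemma 5 and use it to glue curves through subsets of $\Gamma$.

The main new ingredient is Theorem 6, an inverse theorem for products of subspaces. The additive viewpoint comes from [BSZ, MZ, CZ]. Steps 1 and 2 of its proof adapt Hamidoune's isoperimetric method and Petridis's proof of Plünnecke's inequality [Pe]. Lemma 9(ii) is in the spirit of the differential lifting method of [CC].

**Standard facts** (see [H] and [ACGH, Ch. III]). Let $Z$ be a general hyperplane section of a reduced curve $Y\subset\mathbb P^n$.

- **(F1)** If $Y$ is integral and nondegenerate, the monodromy group of $Z$ is the full symmetric group. Moreover $Z$ spans its hyperplane and is in linearly general position there.
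- **(F2)** We have $h_Y(l)-h_Y(l-1)\ge h_Z(l)$, and hence $p_a(Y)\le\sum_{l\ge1}(\deg Y-h_Z(l))$.
- **(F3)** If $Y$ is integral, then $h_Y(l)\le l\deg Y+1$. An integral nondegenerate variety of dimension at least $2$ in $\mathbb P^n$ has $h(2)\ge 3n$.

## 2. Preliminaries

Let $\Gamma$ be a set of $d$ elements. Let $G$ be a group acting on $k$ by automorphisms, and on $\Gamma$ through the full symmetric group. Then $G$ acts semilinearly on the algebra $k^\Gamma$ by $(\sigma v)(\sigma p)=\sigma(v(p))$. Call a subspace *symmetric* if it is $G$-stable.

For subspaces $Y,Z\subset k^\Gamma$, let $YZ$ be the span of their products. Let $Y^\perp$ be the orthogonal of $Y$ for the form $\sum_p v(p)w(p)$. Both operations preserve symmetry. For $S\subset\Gamma$, let $Y_S$ consist of the elements of $Y$ that vanish on $S$. Symmetry on a subset of $\Gamma$ refers to the stabilizer of that subset in $G$.

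A subspace $Y$ of dimension $y$ is *MDS* if its restriction to any $y$ points is bijective. In that case $\dim Y_S=\max(y-|S|,0)$, and every nonzero element of $Y$ has at least $d-y+1$ nonzero values.

**Lemma 4.** *Let $Y,Z$ be nonzero subspaces of dimensions $y,z$.*

*(a) If $Y$ is symmetric, it is MDS.*

*(b) If $Y$ is MDS and the support of $Z$ has $N$ points, then $\dim YZ\ge\min(N,y+z-1)$.*

*(c) Let $Y$ be MDS and $T\subset\Gamma$. If $\dim Y_RZ=\phi(|R|)$ for all $R\subset T$, then $\phi$ is concave on $0\le t\le\min(|T|,y)$.*

*(d) Let $Y,Z$ be symmetric with $\dim YZ=y+z-1+g<d$. Take distinct points $p_1,\dots,p_{y-1}$ and put $Y_i=Y_{\{p_1,\dots,p_i\}}$. Then $\dim(Y_{i-1}Z/Y_iZ)=1+e_i$, where*
$$0\le e_1\le\dots\le e_{y-1},\qquad \sum e_i=g.$$
*In particular $(y-i)e_i\le g$, and $Y_SZ=(YZ)_S$ whenever $|S|\le y-1-g$.*

*Proof.* (a) Restriction to some set of $y$ points is bijective, and all such sets are conjugate under $G$.

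(b) Choose disjoint subsets $I,J$ of the support of $Z$ such that $Z\to k^I$ is bijective and $|J|=\min(N-z,y-1)$. Some element of $Y_J$ vanishes nowhere on $I$. Some element of $Z$ vanishes nowhere on $J$, and $Y\to k^J$ is onto. Hence $YZ\to k^{I\cup J}$ is onto.

(c) Let $|R|\le y-2$, and let $p,q\in T\setminus R$ be distinct. The spaces $Y_{R\cup p}Z$ and $Y_{R\cup q}Z$ have sum $Y_RZ$, and both contain $Y_{R\cup\{p,q\}}Z$.

(d) Evaluation at $p_i$ gives $e_i\ge0$, and (c) gives monotonicity. By (b), $y+z-1<d$, so $\dim Y_{y-1}Z=z$. This gives the sum. The last assertion follows by comparing dimensions, since $e_i=0$ for $i\le y-1-g$. ∎

**Lemma 5.** *Let $g\ge0$ and $n\ge 2g+2$. Two distinct integral nondegenerate curves $D_1,D_2\subset\mathbb P^n$ of degrees at most $n+g$ meet in at most $n+4g+2$ points.*

*Proof.* We argue as in [C+], and may work over $\mathbb C$. Let $Z=Z_1\cup Z_2$ be a general hyperplane section of $D_1\cup D_2$.

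By biduality, a general tangent hyperplane of $D_1$ is simply tangent at one point and otherwise transverse to $D_1\cup D_2$. So the monodromy group of $Z$ contains a transposition of $Z_1$ that fixes $Z_2$ pointwise. By (F1), the group is therefore $\operatorname{Sym}(Z_1)\times\operatorname{Sym}(Z_2)$.

For each $i$, a choice of $i$ general points of $D_1$ and $n-i$ general points of $D_2$ spans a hyperplane. This hyperplane is general, by a dimension count. By monodromy, any $n$ points of $Z$ are then independent. Lemma 4(b) gives $h_Z(l)\ge\min(|Z|,l(n-1)+1)$.

Since $|Z|\le 2n+2g\le 3n-2$, (F2) gives $p_a(D_1\cup D_2)\le(n+2g)+(2g+1)$. On the other hand,
$$p_a(D_1\cup D_2)\ge p_a(D_1)+p_a(D_2)+|D_1\cap D_2|-1\ge |D_1\cap D_2|-1.\qquad∎$$

## 3. The inverse theorem

A *trio* is a triple $(A,B,C)$ of nonzero symmetric subspaces such that $\sum_p v(p)=0$ for all $v\in ABC$. Write $a,b,c$ for their dimensions. The *defect* of the trio is
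$$g=d+1-a-b-c .$$
Since $AB\subset C^\perp$, Lemma 4(b) gives $g\ge0$. If $a\ge2$, evaluation embeds $\Gamma$ as a spanning subset of $\mathbb P(A^*)=\mathbb P^{a-1}$.

**Theorem 6.** *If $a,b\ge 6g+3$ and $c\ge g+2$, then $\Gamma\subset\mathbb P(A^*)$ lies on an integral curve of degree at most $a-1+g=d-b-c$.*

We use induction on $g$, and assume the theorem for all smaller defects.

### Step 0. Reduction to $c=g+2$

Suppose this case is known for defect $g$, and let $c>g+2$. Take any $\Gamma_0\subset\Gamma$ of size $a+b+2g+1$. Then $(A|_{\Gamma_0},B|_{\Gamma_0},C_{\Gamma\setminus\Gamma_0})$ is a trio on $\Gamma_0$, with dimensions $a,b,g+2$ and defect $g$. So $\Gamma_0$ lies on an integral nondegenerate curve of degree at most $a-1+g$.

Two such subsets that differ by one exchange share $a+b+2g>(a-1)+4g+2$ points. By Lemma 5 their curves coincide. Hence a single curve contains all of $\Gamma$.

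From now on $c=g+2$.

### Step 1. Saturation and stability

Suppose $A\ne(BC)^\perp$. Replacing $A$ by $(BC)^\perp$ lowers the defect and preserves $d-b-c$, so we conclude by induction and projection. If $B\neq(AC)^\perp$, we enlarge $B$ and again use induction. So we may assume
$$BC=A^\perp,\qquad Q:=AC=B^\perp .$$
Thus $\dim BC=b+c-1+g$ and $\dim Q=a+c-1+g$.

We claim that we may also assume
$$\dim Q/AC'\le 3\kappa-2\quad\text{for every subspace }0\ne C'\subsetneq C\text{ of codimension }\kappa. \tag{1}$$
Here $C'$ need not be symmetric.

For a subspace $I\subset C$ put $\psi(I)=\dim Q/AI-\operatorname{codim}I$. A nonzero element of $C$ has at least $a+b+g$ nonzero values. So Lemma 4(b) gives $\psi(I)\le g$ for $I\ne0$. Also
$$\psi(I\cap I')+\psi(I+I')\ge\psi(I)+\psi(I'). \tag{2}$$

Suppose $C'$ violates (1), so that $2\kappa-1\le\psi(C')\le g$. Among the proper subspaces of $C$ containing $C'$, choose $C''$ maximizing $\rho=\psi(C'')/\operatorname{codim}C''$. Then $\rho\ge(2\kappa-1)/\kappa\ge1$. The function $\Theta=\psi-\rho\operatorname{codim}$ vanishes on each conjugate $\sigma C''$, and is nonpositive on every subspace containing a conjugate.

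Let $I\ne0$ satisfy $\Theta(I)\ge0$. Then
$$\operatorname{codim}I\le\frac{g}{\rho}\le g-\frac{g(\kappa-1)}{2\kappa-1}\le g+1-\kappa .$$
As $c=g+2$, it follows that $I\cap\sigma C''\ne0$. By (2), $\Theta(I\cap\sigma C'')\ge0$.

Iterating, the symmetric subspace $C^0=\bigcap_\sigma\sigma C''$ is nonzero and satisfies $\psi(C^0)\ge\operatorname{codim}C^0\ge1$. The trio $(A,(AC^0)^\perp,C^0)$ has defect $g'=g-\psi(C^0)<g$, and $\dim C^0\ge g'+2$. The theorem then follows by induction. So we assume (1).

### Step 2. Functions with few poles

Put $\nu=3g+1$, and let $S\subset\Gamma$ have $\nu$ elements. We show that
$$\dim B_SQ_S\le d-\nu-2. \tag{3}$$

Choose distinct points $p_1,\dots,p_{b-1}$ with $S=\{p_1,\dots,p_\nu\}$. Apply Lemma 4(d) to $(B,C)$ to obtain $B_i$ and $e_i$. Choose $\beta_i\in B_{i-1}\setminus B_i$ and put
$$C_i=\{\gamma\in C:\beta_i\gamma\in B_iC\}.$$
This subspace does not depend on $\beta_i$. It lies in $C_{p_i}$ and has codimension $1+e_i<c$ in $C$.

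**Claim.** *For $i>\nu$ we have $\dim Q_S/A_SC_i\le 1+3e_i$.*

If $e_i=0$, then $C_i=C_{p_i}$, and we put $T=\Gamma\setminus\{p_i\}$. Otherwise put $T=\{p_1,\dots,p_{i-1}\}$. In both cases $S\subset T$, and every permutation of $T$ is induced by an element of $G$ preserving $C_i$. Hence
$$o(t)=\dim Q_R/A_RC_i\qquad(R\subset T,\ |R|=t)$$
is well defined. By Lemma 4(a),(c) it is convex for $t\le\min(|T|,a)$. By (1), $1\le o(0)\le1+3e_i$.

Put $t_0=\nu+g+e_i$, so that $t_0\le5g+1<a$. We also have $t_0\le|T|$. This is clear if $e_i=0$. If $e_i\ge1$, then $(b-i)e_i\le g$ gives $b-i+e_i\le g+1$, so $i-1\ge b-g-2+e_i\ge t_0$.

For $|R|=t_0$, the space $C_i$ restricts injectively to $\Gamma\setminus R$, with support of size at least $a+b+g-t_0$. Lemma 4(b) on $\Gamma\setminus R$ gives
$$\dim A_RC_i\ge(a-t_0)+(c-1-e_i)-1,$$
so $o(t_0)\le g+1+e_i$.

If $o(\nu)>o(0)$, convexity and integrality would give $o(t_0)\ge2+(t_0-\nu)=g+2+e_i$. Hence $o(\nu)\le o(0)$, which proves the Claim.

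Multiplication by $\beta_i$ maps $Q_S$ onto $B_{i-1}Q_S/B_iQ_S$. It kills $A_SC_i$, because $\beta_iA_SC_i\subset A_SB_iC\subset B_iQ_S$. Since $\dim B_{b-1}=1$, we get
$$\dim B_SQ_S\le\dim Q_S+\sum_{i=\nu+1}^{b-1}(1+3e_i)\le(d-b-\nu)+(b-1-\nu)+3g .$$
This is (3).

By (3), the orthogonal of $B_SQ_S$ in $k^{\Gamma\setminus S}$ has dimension at least $2$. It is symmetric on $\Gamma\setminus S$, hence MDS. It therefore contains an *injective* function $f:\Gamma\setminus S\to k$.

Say that $f$ *acts on* a subspace $Y$ if, for each $v\in Y_S$, some element of $Y$ agrees with $fv$ outside $S$. This is equivalent to $f\perp Y_S\,(Y^\perp)_S$. So $f$ acts on $Y$ if and only if it acts on $Y^\perp$.

By construction, $f$ acts on $B$ and on $Q$. Lemma 4(d) gives $(BC)_S=B_SC$. So $f$ acts on $BC$, and hence on $A$.

Neither $A$ nor $Q$ has a nonzero element supported on at most $2\nu$ points, because $d-a\ge b>2\nu$. We therefore obtain well-defined linear maps
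$$f:A_S\to A,\qquad f:Q_S\to Q .$$
They satisfy $f(v\gamma)=(fv)\gamma$ for $v\in A_S$ and $\gamma\in C$.

### Step 3. A curve through two points

Let $W\subset\mathbb P(A^*)\times\mathbb P(C^*)$ be the subscheme defined by the kernel of $A\otimes C\to Q$. Its points are the functionals $\xi\in\mathbb P(Q^*)$ for which the bilinear form $\xi(v\gamma)$ has rank one. It contains $\Gamma$ and is preserved by $G$.

Take disjoint sets $S,S'$ of size $\nu$, with functions $f,f'$ as in Step 2. For $z=([s:t],[s':t'])\in\mathbb P^1\times\mathbb P^1$, put $u=sf-t$ and $u'=s'f'-t'$. We use $t/s$ and $t'/s'$ as affine coordinates. Consider
$$Q_{S\cup S'}\xrightarrow{\ (u',\,-u)\ }Q_S\oplus Q_{S'}\xrightarrow{\ u+u'\ }Q. \tag{4}$$

The composite takes values supported on $S\cup S'$, so it is zero. The first map is injective for every $z$. Indeed, if $uv=0$, then $v$ has at most one nonzero value because $f$ is injective, and so $v=0$.

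The alternating sum of the dimensions in (4) is zero. As $z$ varies, (4) thus induces a map between two vector bundles of equal rank on $\mathbb P^1\times\mathbb P^1$. Let $\Delta$ be the zero set of its determinant.

For $Y=A$ or $Q$, let $E_Y(z)\subset Y^*$ be the annihilator of $uY_S+u'Y_{S'}$. Then $\Delta=\{z:E_Q(z)\ne0\}$. Since $Y\to k^{S\cup S'}$ is onto, for finite $x,y$ we have:

- $E_Y(\infty,\infty)=0$;
- $E_Y(\infty,y)$ is spanned by the evaluations at those $p\in S$ with $f'(p)=y$;
- $E_Y(x,\infty)$ is spanned by the evaluations at those $q\in S'$ with $f(q)=x$.

All these spaces have dimension at most one.

Choose $q_0\in\Gamma\setminus(S\cup S')$. Evaluation at $q_0$ shows that $(f(q_0),f'(q_0))\in\Delta$. So $\Delta$ is a curve. Let $\Delta_0$ be a component through this point.

By the list above and the injectivity of $f$ and $f'$, neither $(f(q_0),\infty)$ nor $(\infty,f'(q_0))$ lies on $\Delta$. Hence $\Delta_0$ is not a fibre of either projection. It therefore contains points $(\infty,f'(p))$ and $(f(q),\infty)$ with $p\in S$ and $q\in S'$.

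By semicontinuity, there is an open set $U\subset\Delta_0$ containing these two points on which $\dim E_Q=1$ and $\dim E_A\le1$. So $z\mapsto E_Q(z)$ is a morphism $U\to\mathbb P(Q^*)$.

For $\xi\in E_Q(z)$ and $\gamma\in C$, the functional $v\mapsto\xi(v\gamma)$ lies in $E_A(z)$. Hence the image of $U$ lies in $W$. Its closure is an integral curve $D\subset W$ through the distinct points $p,q\in\Gamma$.

### Step 4. The curve contains $\Gamma$

The cotangent space of $W$ at $p\in\Gamma$ is $Q_p/A_pC_p$. By symmetry its dimension $\tau$ is independent of $p$. We show that $\tau\le1$.

Choose $\gamma_0\in C$ with $\gamma_0(p)=1$. The map $\varphi:A_p\to Q_p/A_pC_p$, $v\mapsto v\gamma_0$, is independent of $\gamma_0$. It is onto, since $A_pC=Q_p$ by Lemma 4(d). Its kernel is symmetric on $\Gamma\setminus\{p\}$. So for $p\notin R$ and $|R|\le c-2$,
$$\dim\varphi(A_{R\cup p})=\min(\tau,\,a-1-|R|).$$

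Suppose $\tau\ge2$. We may take $\gamma_0\in C_R$. The image of $A_RC_R$ in $Q/A_pC_p$ then contains $\varphi(A_{R\cup p})$, as well as an element not vanishing at $p$. Hence
$$\dim A_RC_R-\dim A_{R\cup p}C_{R\cup p}\ge3 .$$
For $|R|=c-1$ we have $\dim A_RC_R=a-c+1$. Summing these inequalities gives
$$\dim Q\ge3(c-1)+a-c+1=a+c+g,$$
which is false.

So $\tau\le1$, and $D$ is the only irreducible component of $W$ through the point $p$ of Step 3. The stabilizer of $p$ in $G$ therefore preserves $D$. It is transitive on $\Gamma\setminus\{p\}$, and $q\in D$. Thus $\Gamma\subset D$.

### Step 5. The degree

The image of $D$ in $\mathbb P(A^*)$ is an integral nondegenerate curve containing $\Gamma$. Let $e$ be its degree. Cut it by a general $v\in A$, and choose one point of $D$ above each of the $e$ intersection points. Call this set $Z$.

Since $Z\subset W$, choosing representatives of its points gives evaluation maps $A,C,Q\to k^Z$ that are compatible with multiplication. By (F1), $A|_Z$ is MDS of dimension $a-1$. The space $C|_Z$ has full support.

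Suppose a nonzero $\gamma\in C$ vanishes on $Z$. Then $Q\to k^Z$ kills the $a$-dimensional space $A\gamma$, and its rank is at least $a-1$. This gives $2a-1\le\dim Q=a+2g+1$, which is false. So $\dim C|_Z=c$.

The map $Q\to k^Z$ kills the $c$-dimensional space $vC$. By Lemma 4(b),
$$a-1+g=\dim Q-c\ \ge\ \min(e,\,a+c-2)=\min(e,\,a+g).$$
Hence $e\le a-1+g$. This proves Theorem 6. ∎

## 4. Hilbert functions

Let $\Gamma\subset\mathbb P^n$ consist of $d$ points in symmetric position, and put $h=h_\Gamma$. By symmetry $x_0$ vanishes nowhere on $\Gamma$. The functions $x_i/x_0$ span a symmetric subspace $V\subset k^\Gamma$, and $\dim V^l=h(l)$. Lemma 4(b) gives the familiar inequality
$$h(i+j)\ge\min(d,\,h(i)+h(j)-1). \tag{5}$$

**Proposition 7.** *Let $1\le i\le j$ with $h(i+j)<d$, and put $g=h(i+j)-h(i)-h(j)+1$. Suppose that $h(i)\ge6g+3$ and $d-h(i+j)\ge g+2$. Then $\Gamma$ lies on an integral curve of degree at most $(h(i+j)-h(j))/i$.*

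*Proof.* The trio $(V^i,V^j,(V^{i+j})^\perp)$ has defect $g$. By Theorem 6, the $i$-th Veronese image of $\Gamma$ lies on an integral curve $D'$ of degree at most $h(i)-1+g=h(i+j)-h(j)$.

We have $d\ge h(i)+h(j)+2g+1>2\deg D'$. So every quadric through these $d$ points contains $D'$. The Veronese variety is cut out by quadrics, so $D'$ is the image of a curve in $\mathbb P^n$ of degree $(\deg D')/i$. ∎

**Proof of Theorem 2.** Take $i=j=1$, so that $g=m-1$. We obtain an integral curve $D\supset\Gamma$ of degree at most $n+m-1$. Since $d>2\deg D$, it lies on every quadric through $\Gamma$. Since $h(2)<3n$, (F3) shows that it is a component of their intersection. ∎

Now let $X\subset\mathbb P^r_{\mathbb C}$ be an integral nondegenerate curve of degree $d$, and put $n=r-1$. Let $k$ be an algebraic closure of $\mathbb C(u_0,\dots,u_n)$. Let $H\cong\mathbb P^n_k$ be the hyperplane $x_r=\sum_{i=0}^nu_ix_i$. By (F1), $\Gamma=X_k\cap H$ is in symmetric position.

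**Proposition 8.** *Under the hypotheses of Theorem 1, $\Gamma$ lies on an integral curve of degree less than $\delta=n+\alpha$.*

*Proof.* Define
$$h_\alpha(l)=\begin{cases}l\delta-\alpha+1,&1\le l\le\lambda,\\ d-\mu,&l=\lambda+1,\\ d,&l\ge\lambda+2.\end{cases}$$
Then $\pi_\alpha=\sum_{l\ge1}(d-h_\alpha(l))$. By (F2), there is a least $l$ with $h(l)<h_\alpha(l)$. Clearly $l\ge2$. Since $\mu\le\alpha\le n$, (5) shows that $l\le\lambda+1$.

The definition of $\mu$ and the bound $\varepsilon<n+\alpha$ give $\mu\ge\varepsilon-n$ and $2\mu\ge\alpha+\varepsilon-n$. The first inequality says that $h_\alpha(\lambda+1)\le(\lambda+1)\delta-\alpha+1$. So in all cases $h(l)\le l\delta-\alpha$.

Write $l=i+j$ with $1\le i\le j$, and define $g$ as in Proposition 7. The minimality of $l$ gives
$$g\le\alpha-1,\qquad h(l)-h(j)<i\delta,\qquad d-h(l)-g\ge d-2h(l)+l\delta-2\alpha+1 .$$
If $l\le\lambda$, the last expression is at least $d-l\delta+1\ge2$. If $l=\lambda+1$, then $h(l)\le d-\mu-1$, and the expression is at least $2\mu+2+n-\alpha-\varepsilon\ge2$. By Proposition 7, **it suffices to find $i\le l/2$ with $h(i)\ge6\alpha-3$.**

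In case (a), take $i=1$.

In case (b), $h(6)\ge6n+1\ge6\alpha-3$, so we are done if $l\ge12$. To reduce to this situation we construct an auxiliary curve.

Put $N=2^{12}$ and $\eta=5N\delta/4$, so that $d\ge8N\delta$. Suppose $h(N)>\eta$. Then (F2) and (5) give
$$p_a(X)\le N\sum_{q\ge0}\max(d-1-q\eta,0)\le\frac{N(d-1+\eta/2)^2}{2\eta}\le\frac45\cdot\frac{(1.08\,d)^2}{2\delta}.$$
But $\pi_\alpha\ge(d-1-\delta)^2/(2\delta)\ge(0.99\,d)^2/(2\delta)$, which is larger. Hence $h(N)\le\eta<d/2$.

Put $m_t=h(2^t)$, and $g_t=m_{t+1}-2m_t+1$ for $0\le t\le11$. Suppose $m_t\le6g_t+2$ for all these $t$. Then $m_{t+1}-\frac87\ge\frac{13}6\big(m_t-\frac87\big)$. Since $(13/12)^{12}>2.6$ and $\delta\le2n-1$, we get
$$m_{12}>2.6\,N\big(n-\tfrac17\big)>1.3\,N\delta>\eta,$$
a contradiction.

So $m_t\ge6g_t+3$ for some $t\le11$. Also $d-m_{t+1}\ge m_{t+1}\ge g_t+2$. Proposition 7 with $i=j=2^t$, followed by (5), gives an integral curve $D\supset\Gamma$ with
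$$\deg D\le\frac{m_{t+1}-1}{2^t}\le\frac{m_{12}-1}{2^{11}}<3\delta .$$

If $\deg D<\delta$, we are done. Otherwise (F1), (F2) and Lemma 4(b) give, for $s\ge2$,
$$h_D(s)-h_D(s-1)\ge\min(\deg D,\,2n-1)\ge\delta .$$
For $s\le11$ we have $s\deg D<d$, so $h(s)=h_D(s)\ge h_\alpha(s)$. Thus $l\ge12$, as required. ∎

## 5. Lifting to a surface

Keep $X$, $H$ and $\Gamma$ as above, and let $D\subset H$ be an integral curve of degree $e$ containing $\Gamma$. Let $\Sigma\subset\mathbb P^r_{\mathbb C}$ be the smallest closed subvariety with $\Sigma_k\supset D$.

The variety $\Sigma$ is integral. It contains $X$, because the points of $\Gamma$ are generic points of $X$. Since $X_k\cap H$ is finite, $\dim\Sigma\ge2$. If $\dim\Sigma=2$, then $\Sigma_k\cap H$ is integral by Bertini's theorem. It then equals $D$, so $\deg\Sigma=e$.

**Lemma 9.** *The variety $\Sigma$ is a surface in each of the following cases:*

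*(i) $X$ is linearly normal, $d>2e$ and $h(2)<3n$;*

*(ii) $e\le2n-1$ and $d>6e$.*

*In case (i), $\Sigma$ is a component of the intersection of the quadrics containing $X$.*

*Proof.* (i) Every quadric through $X$ contains $D$, and hence $\Sigma$. Let $\Sigma'\supset\Sigma$ be a component of the intersection of these quadrics.

Since $H^1(\mathcal I_X(1))=0$, every quadric of $H$ through $\Gamma$ lifts to a quadric through $X_k$. So the integral nondegenerate variety $Y=\Sigma'_k\cap H$ satisfies $h_Y(2)\le h(2)<3n$. By (F3), $Y$ is a curve. Thus $\Sigma'=\Sigma$ is a surface.

(ii) Work in the chart $x_0=1$. Extend the derivations $\partial_i=\partial/\partial u_i$ to $k$. They act on polynomials through their coefficients.

For $p\in\Gamma$, each vector $\partial_ip$ is tangent to $X$ at $p$. Differentiating the equation of $H$ shows that the linear form $x_r-\sum_{j\ge1}u_jx_j$ takes the value $x_i(p)$ on $\partial_ip$. Hence $\partial_ip=x_i(p)\,\partial_0p$.

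Let $F\in k[x_1,\dots,x_n]$ have degree at most $5$ and vanish on $D$. Differentiating $F(p)=0$ shows that $\partial_iF-x_i\partial_0F$ vanishes on $\Gamma$. Since $d>6e$, it vanishes on $D$.

Let $z=(z_1,\dots,z_n)$ be the coordinate functions in $k(D)$. Extend the $\partial_i$ to $k(D)$ by requiring $\partial_iz_1=0$. Put $\theta_i=\partial_i-z_i\partial_0$ for $1\le i\le n$. Applying $\theta_i$ to $F(z)=0$ gives $dF_z(\theta_iz)=0$ for every $F$ as above.

We claim that $v=\theta_iz$ is tangent to $D$. Suppose not. Let $J$ be the homogeneous ideal of forms $F$ with $F(z)=dF_z(v)=0$. It agrees with $I_D$ in degree $5$, and a general linear form $\ell$ is a nonzerodivisor modulo $J$.

At each of the $e$ points of $D\cap\{\ell=0\}$, the vector $v$ and the tangent line of $D$ span a plane. This plane meets $\{\ell=0\}$ in a line. So $J+(\ell)$ vanishes on a scheme $Z$ having length $2$ at each of these points.

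By (F1) and $e\le2n-1$, the reduced points impose independent conditions on quadrics. Multiplying the squares of separating quadrics by linear forms gives $h_Z(5)=2e$. Therefore
$$h_D(5)\ge\sum_{s=0}^5h_Z(s)\ge1+n+3e+2e>5e+1,$$
contradicting (F3). This proves the claim.

Since $\theta_iz_1=0$ and $z_1$ is nonconstant on $D$, the claim gives $\theta_iz=0$. Then $\theta_i$ also kills $z_r=u_0+\sum_{j\ge1}u_jz_j$.

So $\theta_1,\dots,\theta_n$ vanish on $\mathbb C(z_1,\dots,z_r)=\mathbb C(\Sigma)$. They are linearly independent, as their values on $u_1,\dots,u_n$ show. The field $k(D)$ has transcendence degree $n+2$ over $\mathbb C$, so $\dim\Sigma\le2$. ∎

**Proof of Theorem 1.** Proposition 8 gives a curve $D\supset\Gamma$ of degree $e\le\delta-1=r+\alpha-2$. In case (b), Lemma 9(ii) finishes the proof.

In case (a) we have $d>2e$. By (F3), $h(2)\le2e+1\le2n+2\alpha-1<3n$. So Lemma 9(i) finishes the proof if $X$ is linearly normal.

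Otherwise $X$ is an isomorphic projection of a nondegenerate curve $X'\subset\mathbb P^{r+1}$. Passing from $(r,\alpha)$ to $(r+1,\alpha-1)$ preserves $\delta,\lambda,\varepsilon$ and does not increase $\mu$. Hence
$$p_a(X')>\pi_\alpha(d,r)\ge\pi_{\alpha-1}(d,r+1).$$
For $\alpha=1$ this contradicts Castelnuovo's bound. For $\alpha>1$, induction on $\alpha$ puts $X'$ on an integral surface of degree at most $\delta-1$. The projection of that surface contains $X$ and has degree at most $\delta-1<d$. It is therefore a surface, as required. ∎

**Proof of Corollary 3.** Resolve the base points of the canonical system, and let $M$ be its moving part. A general curve $\tilde X\in|M|$ maps birationally onto a hyperplane section $X\subset\mathbb P^r$ of the canonical image. Here $r=p_g-2$ and $d=M^2\le K^2$. The canonical image is linearly normal, and so is $X$, because $q=0$.

By adjunction, $K_{\tilde X}-2M|_{\tilde X}$ is effective. The residue theorem then gives a nowhere vanishing $w\in k^\Gamma$ orthogonal to $V^3$. So $wV\subset(V^2)^\perp$, and $d-h(2)\ge r$. Consequently
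$$g:=h(2)-2r+1\le K^2-3p_g+7 .$$
The hypothesis $6K^2\le19p_g-47$ now gives $r\ge6g+3$.

Apply Proposition 7 with $i=j=1$, and then Lemma 9(i). The intersection of the quadrics through $X$ has a surface component containing $X$, of degree at most $r-1+g\le K^2-2p_g+4$.

By linear normality, this intersection is a general hyperplane section of the intersection of the quadrics through the canonical image. The latter therefore has a threefold component of the same degree containing the canonical image. ∎
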